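\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\nug}{\nu_{\mathrm{Gauss}}}
\newcommand{\eps}{\epsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bb}{\mathbf b}
\newcommand{\pr}{\mathsf P}

\begin{document}
\title{On the continued fractions of almost all multiples of a number}
\author{Claude}
\date{Autonomous unpublished manuscript}

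\begin{abstract}
We prove that for every real quadratic irrational $\alpha$, the statistics of the period of the continued fraction of $n\alpha$ approach the Gauss--Kuzmin statistics along a set of integers $n$ of density one. This was known under the generalized Riemann hypothesis. The result is in fact uniform. For $n\le N$ it holds for all quadratic irrationals, and all rationals of denominator at least $N$, whose digits have geometric mean at most $\exp(N^\delta)$. A version holds for every badly approximable number. These statements follow from a theorem on an arbitrary invariant measure for the geodesic flow, with no assumption on its entropy: its $n$th Hecke translate is nearly proportional to the Haar measure for almost all $n$. The main tools are entropy at many scales and growth in $\SL_2(\F_p)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Continued fractions}
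Let $\alpha=[a_0;a_1,a_2,\dots]$ be a real number. We call $a_1,a_2,\dots$ its \emph{digits} and write $p_i/q_i$ for its convergents. A \emph{pattern} is a finite sequence $w$ of positive integers, and $I_w\subset[0,1]$ is the interval of numbers whose digits begin with $w$. If $w$ occurs among the digits of $\alpha$ with an asymptotic frequency, we denote this frequency by $D(\alpha,w)$. Since the Gauss map is ergodic, Lebesgue almost every $\alpha$ satisfies
\[
D(\alpha,w)=\nug(I_w)=\frac1{\log 2}\int_{I_w}\frac{dx}{1+x}.
\]

Multiplication by an integer $n$ rewrites the digits in a way that depends on the whole history of the expansion modulo $n$. We show that for most $n$ the outcome has nearly the Gauss--Kuzmin statistics. This holds whatever the digits of $\alpha$ were, provided only that they were not enormous.

\subsection{Quadratic irrationals}
The digits of a quadratic irrational are eventually periodic, so its frequencies exist. Aka and Shapira \cite{AS} proved that $D(n\alpha,w)\to\nug(I_w)$ when $n\to\infty$ through integers composed of a fixed finite set of primes. They recorded an example of Ubis showing that this can fail along other sequences, and asked which multipliers are allowed. Aka \cite{A} showed that almost all integers are allowed if the generalized Riemann hypothesis (GRH) holds. The simplest of our results removes this hypothesis.

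\begin{theorem}\label{t:quad}
Let $\alpha$ be a real quadratic irrational. There is a set of positive integers $n$ of natural density one along which $D(n\alpha,w)\to\nug(I_w)$ for every pattern $w$. More precisely, for every $w$ and $\eps>0$ there is $c>0$ such that
\[
\#\{n\le N:\ |D(n\alpha,w)-\nug(I_w)|>\eps\}\ll_{\alpha,w,\eps}\frac{N}{(\log N)^{c}}.
\]
\end{theorem}

\subsection{Structure of the paper}
In \S\ref{s:results} we state the results on continued fractions, chiefly the uniform Theorem~\ref{t:uniform}, and discuss earlier work. In \S\ref{s:prelim} we fix notation. The main dynamical results, Theorems~\ref{t:main} and~\ref{t:box}, are stated in \S\ref{s:main} and compared with other approaches in \S\ref{s:other}. We prove them in \S\ref{s:proof} using an equidistribution criterion, Theorem~\ref{t:crit}. In \S\ref{s:appl} we deduce the results on continued fractions. The criterion is proved in \S\ref{s:crit} and \S\ref{s:lemmas}.

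\section{Some results and open problems}\label{s:results}

\subsection{Early preliminaries}
For irrational $\alpha$ put $\cL(\alpha)=\limsup_i\frac1i\log q_i$. If $\alpha\in\Q\smallsetminus\Z$ has denominator $q$ and $K$ digits (the last one at least $2$), put $\cL(\alpha)=\frac1K\log q$, and let $D(\alpha,w)$ be the number of occurrences of $w$ divided by $K$. Up to an error of at most $\log2$, the \emph{L\'evy constant} $\cL(\alpha)$ is the logarithm of the geometric mean of the digits. We call $\alpha$ \emph{$(w,\eps)$-normal} if $D(\alpha,w)$ is defined and $|D(\alpha,w)-\nug(I_w)|\le\eps$.

\begin{definition}
Let $k\ge1$ be an integer and let $s\ge k$. A \emph{$(k,s)$-ladder} is a product of $k(k+1)$ primes, one from each of the ranges
\begin{equation}\label{e:ranges}
1+\frac{i-1}{k}<\frac{\log p}{2^js}\le 1+\frac ik,\qquad 0\le j\le k,\quad 1\le i\le k.
\end{equation}
We call $j$ the \emph{level} of the range.
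\end{definition}

\subsection{Results}

\begin{theorem}\label{t:uniform}
For every pattern $w$ and every $\eps>0$ there are $\delta>0$ and $N_0$ with the following property. Let $N\ge N_0$. Let $\alpha$ be a real quadratic irrational, or a rational number with denominator at least $N$, and assume that $\cL(\alpha)\le N^\delta$. Then for all but at most $\eps N$ of the integers $n\le N$, the number $n\alpha$ is $(w,\eps)$-normal and $\cL(n\alpha)\le\delta^{-1}\cL(\alpha)$.
\end{theorem}

\begin{remark}
Here are three special cases, with $C=1/\delta$ and $N\ge N_0$.
\begin{enumerate}
\item A quadratic irrational of discriminant $\Delta$ has $\cL(\alpha)\le\log\Delta$. The theorem therefore applies, in any field, once $N\ge(\log\Delta)^C$.
\item If $a/q$ is reduced and $(\log q)^C\le N\le q$, then most of the fractions $a/q,2a/q,\dots,Na/q$ are $(w,\eps)$-normal.
\item Applying (1) to $\alpha/n'$, for a fixed quadratic $\alpha$, shows that $(n/n')\alpha$ is $(w,\eps)$-normal for all but $o(N^2)$ pairs $n,n'\le N$.
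\end{enumerate}
\end{remark}

\begin{example}\label{ex}
(1) Let $M=\operatorname{lcm}(1,\dots,N)$ and $\alpha=[0;\overline M]$. Then $\cL(\alpha)\sim N$, and $n\alpha=[0;\overline{M/n,Mn}]$ for every $n\le N$. So the hypothesis cannot be weakened to $\cL(\alpha)\le 2N$.

(2) Let $M$ be the product of the primes up to $N$ that split in $\Q(\sqrt5)$. Choose $b$ with $b^2\equiv5\pmod{4M}$ and put $\alpha=(b+\sqrt5)/2M$. Whenever $n\mid M$, the number $n\alpha$ has discriminant $5$ and so has period $(1)$. Thus there can be $\gg N/\sqrt{\log N}$ exceptions in Theorem~\ref{t:uniform}.
\end{example}

For a general irrational the frequencies need not exist. Let $D_Q(\alpha,w)$ be the proportion of the indices $i$ with $q_i\le Q$ for which $(a_{i+1},a_{i+2},\dots)$ begins with $w$.

\begin{theorem}\label{t:irr}
For every $w$ and $\eps>0$ there are $\delta>0$ and $N_0$ with the following property. If $N\ge N_0$ and $\alpha$ is irrational with $\cL(\alpha)\le N^\delta$, then for all sufficiently large $Q$,
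\[
\#\{n\le N:\ |D_Q(n\alpha,w)-\nug(I_w)|>\eps\}\le\eps N.
\]
In particular this holds for every badly approximable $\alpha$ and all large $N$.
\end{theorem}

For a fixed quadratic irrational, there is a condition on the sizes of the prime factors of $n$ that suffices up to very few exceptions.

\begin{theorem}\label{t:ladder}
Let $\alpha$ be a real quadratic irrational, $w$ a pattern and $\eps>0$. There is $k$ such that the following holds for all large $N$ and all $s\ge k\log\log N$. Among the integers $n\le N$ divisible by a $(k,s)$-ladder, there are at most $Ne^{-s/k}$ for which $n\alpha$ is not $(w,\eps)$-normal.
\end{theorem}

For $s\asymp\log N$ this saves a power of $N$. The theorem reaches some sets of multipliers of density zero.

\begin{corollary}\label{c:shift}
Let $\alpha$ be a real quadratic irrational and $b\neq0$ an integer. Then $D((p+b)\alpha,w)\to\nug(I_w)$ for every $w$, along a set of primes $p$ of relative density one.
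\end{corollary}

\subsection{References to existing results}
The closest works are \cite{AS} and \cite{A}; see also \cite{AE}. Besides the conditional form of Theorem~\ref{t:quad}, Aka obtains convergence along an infinite set of primes, and along almost all primes under GRH. Both papers give rates of convergence, which we do not.

For rationals, David and Shapira \cite{DS} proved that $a/q$ has nearly the Gauss--Kuzmin statistics for almost all $a$ modulo $q$. David, Kim, Mor and Shapira \cite{DKMS} saved a power of $q$ in the number of exceptions, which covers sets of $q^{1-c}$ numerators. Theorem~\ref{t:uniform} covers progressions whose length is a power of $\log q$.

Patterns in the multiples of a badly approximable number were studied by Einsiedler, Fishman and Shapira \cite{EFS}. Under a positive entropy assumption, Aka and Gonen Cohen \cite{AG} proved equidistribution of the Hecke translates of degree $p^k$ for almost all $k$, using Lindenstrauss' measure rigidity \cite{L}. They deduced the Gauss--Kuzmin statistics in selected windows of the expansion of $p^k\alpha$. Theorem~\ref{t:irr} has no entropy assumption and concerns all long initial segments.

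\subsection{Some open problems}
\begin{enumerate}
\item Does Theorem~\ref{t:quad} hold unconditionally along almost all primes? Our method needs multipliers with many prime factors.
\item Do the closed geodesics of $n\alpha$ retain all their mass for almost all $n$, unconditionally? We show that a positive part of the mass remains and that this part equidistributes. That is enough for the digit statistics.
\item Does Theorem~\ref{t:uniform} hold with an exponent in the hypothesis $\cL(\alpha)\le N^\delta$ that is independent of $w$ and $\eps$?
\end{enumerate}

\section{Preliminaries}\label{s:prelim}

Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$. We identify $X=\Gamma\backslash G$ with the space of unimodular lattices $\Z^2g$ of row vectors, and write $m_X$ for its Haar probability measure. The geodesic flow is right multiplication by $a(t)=\operatorname{diag}(e^{t/2},e^{-t/2})$. We put $A_T\phi(x)=\frac1T\int_0^T\phi(xa(t))\,dt$. Matrix norms are operator norms.

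Many statements below concern a sequence of data whose index is suppressed. The symbol $o(\cdot)$ refers to this sequence, and \emph{with high probability} means with probability $1-o(1)$.

\subsection{Height}
If $v$ is a shortest nonzero vector of $x\in X$, put $h(x)=\max(0,-2\log|v|)$. The set $\Omega=\{h\le2\}$ is compact.

\begin{lemma}\label{l:height}
\begin{enumerate}
\item We have $|h(xa(t))-h(x)|\le|t|$. In one of the two time directions $h(xa(t))$ decreases monotonically to $0$, and it reaches any level $h'\in[0,h(x)]$ within time $h(x)-h'+1$.
\item If $\Lambda\subset x$ has index $n$ and $x'=n^{-1/2}\Lambda$, then $|h(x')-h(x)|\le\log n$.
\item If moreover $n=p$ is prime, and either $h(x)=0$ or $v\notin\Lambda$, then
$h(x')\le\max(h(x)-\log p,\ \log p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On an interval where $h(xa(t))$ is positive, it equals $-\log(v_1^2e^t+v_2^2e^{-t})$ for one lattice vector $(v_1,v_2)$. This gives (1). Part (2) follows from $nx\subset\Lambda\subset x$. For (3), if $v\notin\Lambda$, then a nonzero vector of $\Lambda$ is either a multiple of $pv$ or has length at least $1/|v|$.
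\end{proof}

\subsection{Coding}
Choose measurably a reduced basis $g(x)\in G$ of each $x\in X$, so that $\|g(x)\|\ll e^{h(x)/2}$. Define $c_T(x)\in\Gamma$ by
\[
g(x)a(T)=c_T(x)\,g(xa(T)).
\]
Then $c_{T+T'}(x)=c_T(x)c_{T'}(xa(T))$. The \emph{block} $\bb_T(x)$ is $c_T(x)$ if $\|c_T(x)\|\le e^T$, and is a dummy symbol otherwise. It takes $e^{O(T)}$ values. Given $B,T\ge1$, we call $x$ \emph{low} if $h(xa(t))\le B$ for $0\le t\le T$. In that case $\|c_T(x)\|\ll e^{T/2+B}$.

\begin{lemma}\label{l:code}
\begin{enumerate}
\item Let $x,x'$ be low with $c_T(x)=c_T(x')$, and put $z=g(x)^{-1}g(x')$. For $0\le t\le T$, the matrix $a(-t)za(t)$ has off-diagonal entries $O(e^{B-\min(t,T-t)})$. Its diagonal entries are independent of $t$ and are $O(e^B)$.
\item A coset of a virtually cyclic subgroup of $\Gamma$ contains $O(e^{2B}+T)$ of the matrices $c_T(x)$ with $x$ low.
\end{enumerate}
\end{lemma}
\begin{proof}
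(1) Both $z$ and $a(-T)za(T)=g(xa(T))^{-1}g(x'a(T))$ have norm $O(e^B)$. Conjugation by $a(t)$ multiplies the off-diagonal entries by $e^{\mp t}$.

(2) The group $\Gamma$ has a free subgroup of index $12$, so we may assume that our subgroup is infinite cyclic. If its generator is hyperbolic, the coset contains $O(T+B)$ matrices of norm $O(e^{T/2+B})$. Otherwise the coset lies in $\{\pm\gamma_1u^j\gamma_2:j\in\Z\}$, where $\gamma_1,\gamma_2\in\Gamma$ and $u$ acts on the upper half plane as translation by $1$.

View $h$ as a $1$-Lipschitz $\Gamma$-invariant function on the upper half plane. It is at least the logarithm of the imaginary part. If $\gamma=c_T(x)$ with $x$ low, the segment $g(x)a(t)i$ has its ends within $B+O(1)$ of $i$ and $\gamma i$. By convexity, $h\le 2B+O(1)$ on $[i,\gamma i]$, and hence on $[\gamma_1^{-1}i,\gamma_2i+j]$. A geodesic segment reaches imaginary part at least half the horizontal distance between its ends. This leaves $O(e^{2B})$ values of $j$.
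\end{proof}

\subsection{Digits}
For $\alpha\in\R$ let $x_\alpha=\{(p-\alpha q,q):p,q\in\Z\}\in X$. We use the classical link with continued fractions in the following form. The empty pattern $\varnothing$ is allowed.

\begin{lemma}\label{l:digits}
For each $w$ there is a bounded function $f_w\ge0$, supported in $\Omega$ and continuous $m_X$-almost everywhere, with the following properties. For all $\alpha$ and $0\le T_1\le T_2$, the integral $\int_{T_1}^{T_2}f_w(x_\alpha a(t))\,dt$ differs by $O_w(1)$ from the number of $i$ such that $T_1\le2\log q_i\le T_2$ and $(a_{i+1},\dots)$ begins with $w$. Moreover $m_X(f_w)=\nug(I_w)\,m_X(f_\varnothing)>0$.
\end{lemma}
\begin{proof}
Let $C_w$ be the set of lattices with a basis $r(\pm1,v),\ r(\mp u,1)$, where $0<u,v<1$, $u\in I_w$ and $r^2(1+uv)=1$. Such a basis is a pair of consecutive relative minima, and the relative minima of $x_\alpha$ are the vectors $\pm(p_i-\alpha q_i,q_i)$. So, apart from $O(1)$ indices at the ends of the expansion, the orbit of $x_\alpha$ meets $C_\varnothing$ exactly at the times
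\[
\log\bigl(q_i/|p_{i-1}-\alpha q_{i-1}|\bigr)=2\log q_i+O(1),
\]
and then $u=[0;a_{i+1},\dots]$. Let $f_w(x)$ count the $t\in[0,1]$ with $xa(t)\in C_w$. It is bounded, because the coordinates of relative minima change by a factor of at least $2$ every two steps. Its discontinuities lie in a two-dimensional set. The last assertion follows by taking a Lebesgue typical $\alpha$.
\end{proof}

\section{Branches of the Hecke graph and the main theorem}\label{s:main}

\subsection{Branches}
A \emph{branch} is a family $y=(\Lambda_n)_{n\ge1}$ of lattices such that $\Lambda_1\in X$, $\Lambda_n\subset\Lambda_m$ whenever $m\mid n$, and $\Lambda_1/\Lambda_n$ is cyclic of order $n$. These are the generalized branches of \cite{AS}, with all primes allowed. They form a locally compact $G$-space $\hat X$, an inverse limit of finite covers of $X$. The maps
\[
x_n:\hat X\to X,\qquad x_n(y)=n^{-1/2}\Lambda_n,
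\]
are proper and equivariant. For a measure $\lambda$ on $\hat X$, its $n$th \emph{Hecke translate} is $\lambda_n=(x_n)_*\lambda$.

The branch $y_\alpha$ of a real number $\alpha$ is given by $\Lambda_n=\{(p-\alpha q,q):n\mid q\}$. It satisfies
\begin{equation}\label{e:branch}
x_n(y_\alpha)=x_{n\alpha}\,a(-\log n).
\end{equation}
For a quadratic irrational $\alpha$ we fix a weak limit $\lambda^\alpha$ of the measures $\frac1T\int_0^T\delta_{y_\alpha a(t)}\,dt$ as $T\to\infty$.

\begin{definition}
A measure $\lambda$ on $\hat X$ is \emph{$N$-admissible, of weight $\rho$,} in each of the following two cases.
\begin{itemize}
\item[(I)] $\lambda$ is invariant under the flow, has mass at most $1$, and $\rho=\lambda_1(\Omega)$.
\item[(R)] $\lambda$ is the law of $y_\alpha a(t)$ for $t$ uniform in $I=[\log 2N,\ 2\log q+3\log N]$, where $\alpha$ is a rational with denominator $q\ge N$ and $K$ digits. Here $\rho=(K+\log N)/\log q$.
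\end{itemize}
\end{definition}

Type (R) is needed only for the rational case of Theorem~\ref{t:uniform}.

\begin{theorem}\label{t:main}
Let $\phi,\psi\in C_c(X)$ with $\psi\ge0$ and $\psi\neq0$, and let $\eps>0$. There are $\delta>0$ and $N_0$ such that the following holds. If $N\ge N_0$ and $\lambda$ is $N$-admissible of weight $\rho\ge N^{-\delta}$, then all but at most $\eps N$ of the integers $n\le N$ satisfy
\begin{equation}\label{e:main}
\lambda_n(\psi)\ge\delta\rho\qquad\text{and}\qquad
\Bigl|\frac{\lambda_n(\phi)}{\lambda_n(\psi)}-\frac{m_X(\phi)}{m_X(\psi)}\Bigr|\le\eps.
\end{equation}
\end{theorem}

\subsection{Boxes}
Put $l=k(k+1)$. Cut each range of $\log p$ in \eqref{e:ranges}, once and for all, into intervals of length between $1/(4l)$ and $1/(2l)$. Choose one interval in each range, let $\cP_{j,i}$ be the set of primes belonging to it, and let $m\ge1$ be an integer. The set
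\[
\cX=\Bigl\{m\prod_{j,i}p_{j,i}:\ p_{j,i}\in\cP_{j,i}\Bigr\}
\]
is a \emph{$(k,s)$-box}, and the sets $\cP_{j,i}$ are its \emph{sides}. The ratio of two elements of a box is at most $e^{1/2}<2$. Theorem~\ref{t:main} will follow from a statement about a single box.

\begin{theorem}\label{t:box}
Consider a sequence of $(k,s)$-boxes $\cX\subset[1,2N]$, subsets $\cB\subset\cX$, and $N$-admissible measures $\lambda$ of weight $\rho$, with
\[
k\to\infty,\qquad k+\log\log N=o(s),\qquad \rho\ge e^{-o(s)}.
\]
Assume one of the following:
\begin{itemize}
\item[(i)] $|\cB|\gg|\cX|$;
\item[(ii)] $|\cB|\ge e^{-o(s)}|\cX|$, and $\lambda=\lambda^\alpha$ for a fixed quadratic irrational $\alpha$.
\end{itemize}
Then there are numbers $\omega\gg\rho s/\log N$ such that for every $\phi\in C_c(X)$,
\[
\frac1{|\cB|}\sum_{n\in\cB}\bigl|\omega^{-1}\lambda_n(\phi)-m_X(\phi)\bigr|\longrightarrow0.
\]
\end{theorem}

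\section{Relations to other arguments}\label{s:other}

The length of the closed geodesic of $n\alpha$ is governed by the order of a unit of $\Q(\alpha)$ modulo $n$. The approach through Duke's theorem \cite{AE,A} compares this geodesic with the union of all geodesics of the same discriminant. It needs the order to be close to $n$, and this is where GRH enters. In the range of Theorem~\ref{t:uniform} the geodesic can be as short as a power of the logarithm of its discriminant, so the comparison gives nothing even under GRH. We never estimate the order. Instead we compare the measures $\lambda_n$ with one another.

Measure rigidity, as used in \cite{EFS,AG}, applies to limits that are invariant or recurrent in a fixed $p$-adic direction. Averages over $n\le N$ have no evident invariance of this kind, since a typical integer is divisible only by a small power of $p$. Our argument works at a finite scale, with primes that tend to infinity.

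The factor $\omega$ in Theorem~\ref{t:box} appears because we have no control over the largest prime factors of $n$. They might send the geodesic on long excursions to the cusp. Such an excursion takes up time but contributes only one digit, which is why \eqref{e:main} suffices for continued fractions.

\section{Proofs of Theorems~\ref{t:main} and~\ref{t:box}}\label{s:proof}

\subsection{Strategy}
We rely on the following criterion, proved in \S\ref{s:crit}. It says that if the entropy of a random geodesic grows linearly and at a positive rate around the scale $\log d$, then any Hecke neighbour of degree $d$ equidistributes. Here $H$ denotes Shannon entropy.

\begin{theorem}\label{t:crit}
There is an absolute constant $C_0$ with the following property. Let $T\to\infty$, and let $(x,\Lambda')$ be a sequence of random pairs, where $x\in X$ and $\Lambda'\subset x$ is a sublattice of random index $d$. Suppose that $d=pp'$ with primes $p<p'\le2p$, and that $C_0T\le\log d\ll T$. Assume the following, for every fixed $R$ that is a power of $2$.
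\begin{itemize}
\item[(H1)] The laws of $(x,\Lambda')$ and $(xa(t),\Lambda'a(t))$ differ by $o(1)$ in total variation, uniformly for $0\le t\le RT$.
\item[(H2)] $h(x)/T\to0$ in probability.
\item[(H3)] $H(\bb_{RT}(x))=R\,H(\bb_T(x))+o(T)$.
\item[(H4)] For any sets $S\subset\Gamma$ with $|S|=e^{o(T)}$, we have $c_T(x)\notin S$ with high probability.
\end{itemize}
Then $A_T\phi(d^{-1/2}\Lambda')\to m_X(\phi)$ in probability, for every $\phi\in C_c(X)$.
\end{theorem}

We will apply this to $x=x_n(y)$, with $n$ random in $\cB$. The ladder is used three times. It brings the geodesic down from the cusp, which gives (H2). Its primes create entropy, which gives (H4). Finally, exchanging one of its primes makes the law of $x$ a Hecke neighbour of itself at any of many scales, and (H3) must hold at one of them.

Until \S\ref{ss:conclude} we work in the setting of Theorem~\ref{t:box}. By the prime number theorem, a side whose primes have size $P$ has $P^{1-o(1)}$ elements. In particular every side has at least $e^{0.9s}$ elements.

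\subsection{The window}
Let $L$ be the minimum of $\log(n/m)$ over $n\in\cX$. Then $L\ge2^ks$ and $L+\log m\le\log2N$. Put
\[
W=\{y\in\hat X:\ h(x_m(y))\le L\},\qquad\omega=\lambda(W),\qquad\lambda_W=\omega^{-1}\lambda|_W.
\]

\begin{lemma}\label{l:window}
\begin{enumerate}
\item We have $\omega\gg\rho L/\log N$. In particular $\omega\ge e^{-o(s)}$.
\item For $0\le t\le L$, the flow $a(t)$ moves $\lambda_W$ by $O(t/L)$ in total variation.
\item For $\phi\in C_c(X)$ and $n\in\cX$, we have $\omega^{-1}\lambda_n(\phi)=\int\phi\circ x_n\,d\lambda_W+O_\phi(1/L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x_1(y)\in\Omega$ then $h(x_m(y))\le\log m+2$. By Lemma~\ref{l:height} the orbit of $x_m(y)$ reaches height $0$ within time $\log m+3$, and has height at most $L$ for time $L$ on either side. Hence
\[
1_\Omega(x_1(y))\le\frac1L\int_{|t|\le2\log N}1_W(ya(t))\,dt.
\]
In type (I), integrating gives (1).

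In type (R), let $|W|=\omega|I|$ be the time spent in $W$. Integrating over the times in $[4\log N,2\log q]$ and using Lemma~\ref{l:digits} gives $K\ll\log N+|W|(\log N)/L$. Also $h(x_m(y_\alpha)a(t))=t-t^*$ for $t\ge t^*$, where
\[
t^*=\log(\operatorname{lcm}(q,m)^2/m)\in[\log N,\ 2\log q+\log m].
\]
So $|W|\ge L-1$. Since $|I|\asymp\log q$, these two bounds give (1).

Along any orbit, $W$ is a union of intervals of length at least $2L$. Consider an orbit segment that spends time $\tau$ in $W$. The times within distance $t\le L$ of the boundary of $W$, or of an end of the segment, have measure $O(t+t\tau/L)$. In type (R) we have $\tau\gg L$. In type (I) we average over segments whose length tends to infinity. Either way these times have $\lambda$-measure $O(t\omega/L)$, which proves (2).

If $y\notin W$ and $\phi(x_n(y))\ne0$, then $h(x_m(y))\le L+O_\phi(1)$. So $y$ is within time $O_\phi(1)$ of the boundary of $W$, and (3) follows in the same way.
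\end{proof}

From now on $y$ has law $\lambda_W$, the integer $n$ is uniform in $\cB$ and independent of $y$, and $x=x_n(y)$.

\subsection{Aligned forms}
A \emph{form} on a branch $y=(\Lambda_n)$ is a homogeneous polynomial $f$ of degree $1$ or $2$ on $\R^2$ which, in a basis of $\Lambda_1$, has coprime integer coefficients and is irreducible over $\Q$. A prime $p$ \emph{fits} $f$ if $f(\Lambda_p)\subset p\Z$. The linear forms are $\det(v,\cdot)$ with $v\in\Lambda_1$ primitive, and $p$ fits this form exactly when $v\in\Lambda_p$.

A form is \emph{aligned} if, for some side $\cP$, at least $e^{-s/10}|\cP|$ of the primes in $\cP$ fit it. A linear form is \emph{small} if $|v|^2<2N$. In case (ii), and only then, we also call a quadratic form small if its coefficients in the standard coordinates of $\R^2$ are at most $N^3$ in absolute value.

The next argument is modelled on the classical proof that an integer has large order modulo most primes; see \cite{EM}.

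\begin{lemma}\label{l:aligned}
With high probability, $y$ carries no small aligned form.
\end{lemma}
\begin{proof}
Transport forms along the flow; this preserves alignment. Fix an orbit segment of length $R=e^{s/2}$, and consider the forms that are small somewhere on it. Two non-proportional ones have a nonzero integer resultant of size $e^{O(R)}$. Every prime that fits both divides this resultant, so there are $O(R)$ such primes.

Suppose $M=\lceil2e^{s/10}\rceil$ pairwise non-proportional forms were aligned for the same side $\cP$. Inclusion--exclusion would give $|\cP|\ge2|\cP|-O(M^2R)$, which contradicts $|\cP|\ge e^{0.9s}$. So only $O(le^{s/10})$ of our forms are aligned.

We claim that each of them is small at points of $W$ only for a total time $O(\log N)$. On $W$ we have $h(x_1)\le\log2N$. So in the linear case $(2N)^{-1}\le|va(t)|^2<2N$ at these times, and the claim follows.

In the quadratic case $\lambda=\lambda^\alpha$. Let $\Delta$ and $A$ be the discriminant and leading coefficient of the primitive integral quadratic form $F(p,q)$ that vanishes at $(\alpha,1)$. On $y_\alpha a(t)$ this form tends to $\pm f_0$, where $f_0=\sqrt\Delta\,v_1v_2$. Hence $f_0$ is a form on every branch in the support of $\lambda^\alpha$. Only primes dividing $F(1,0)=A$ fit it, so it is not aligned.

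Let $f=b_1v_1^2+b_2v_1v_2+b_3v_2^2$ be a form other than $\pm f_0$. Its discriminant $b_2^2-4b_1b_3$ is an integer, and so is its joint discriminant $b_2\sqrt\Delta$ with $f_0$. Therefore $4b_1b_3\Delta\in\Z$. Also $b_1b_3\ne0$, since $f$ and $f_0$ have no common root. Thus $|b_1b_3|\ge1/(4\Delta)$. The flow multiplies $b_1$ and $b_3$ by $e^{\mp t}$, and the claim follows.

So the points of $W$ carrying a small aligned form occupy a proportion $O(le^{-2s/5}\log N)$ of the segment. In type (I), their $\lambda$-measure is therefore $O(e^{-s/3})=o(\omega)$. The same holds in type (R) if $|I|\ge R$.

If $|I|<R$, there are no such points at all. Indeed, a small linear form comes from a vector $(p-\alpha q',q')$ with $|q'|\le e^{O(R)}$, and $q'\neq0$ because $t\ge\log2N$ on $I$. Only the $O(R)$ primes dividing $q'$ fit it.
\end{proof}

\subsection{Descending the ladder}

\begin{lemma}\label{l:descend}
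With high probability, $h(x)\le2s$.
\end{lemma}
\begin{proof}
Fix $y\in W$ with no small aligned form. First let $n$ be uniform in the whole box, and reveal its primes in decreasing order $p_1>\dots>p_l$. Put $m_i=mp_1\cdots p_i$ and $h_i=h(x_{m_i}(y))$.

Suppose $h_{i-1}>0$. The shortest vector of $\Lambda_{m_{i-1}}$ then has squared length less than $2N$. It equals $ev$, with $v$ primitive in $\Lambda_1$ and $e\mid m_{i-1}$. If it lies in $\Lambda_{m_i}\subset\Lambda_{p_i}$, then $p_i$ divides $m$ or fits the small form $\det(v,\cdot)$. This has probability at most $2e^{-s/10}$.

By Lemma~\ref{l:height}(3), outside an event of probability $2le^{-s/10}$ we have $h_i\le\max(h_{i-1}-\log p_i,\log p_i)$ for all $i$. Since $h_0\le L$, it follows that
\[
h_l\le\max\Bigl(0,\ \max_i\Bigl(\log p_i-\sum_{i'>i}\log p_{i'}\Bigr)\Bigr)\le2s.
\]
The last step holds because, for $k\ge4$, a prime of level $j\ge1$ is smaller than the product of the primes of level $j-1$. Conditioning on $n\in\cB$ multiplies probabilities by at most $e^{o(s)}$.
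\end{proof}

Now let $T=2^js$ with $k/3\le j\le2k/3$, so that $s=o(T)$ and $T=o(L)$. Sample the orbit at the multiples of a small fraction of $T$, and use Lemma~\ref{l:window}(2), Lemma~\ref{l:descend} and the Lipschitz property of $h$. For fixed $R$ this gives
\begin{equation}\label{e:low}
T^{-1}\max_{0\le t\le RT}h(xa(t))\to0\quad\text{in probability.}
\end{equation}
In particular there is $B=o(T)$ for which $x$ is low with high probability.

\subsection{Positive entropy}
The next lemma adapts an idea of Bourgain and Lindenstrauss \cite{BL}: Hecke correspondences that nearly preserve a geodesic lie in one quadratic field. Example~\ref{ex}(2) shows that this obstruction really occurs.

\begin{lemma}\label{l:entropy}
Condition \textup{(H4)} holds for any choice of $T$ as above.
\end{lemma}

We need a consequence of Gallagher's prime number theorem \cite[Theorem 7]{G}. There is an absolute $c_1\in(0,1)$ such that, if $P$ is large and $P^{1-c_1}\le P'\le P$, then at least a third of the primes in $(P,P+P']$ are inert in any given quadratic field of absolute discriminant at most $P^{c_1}$. An exceptional zero only increases the number of inert primes.

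\begin{proof}
Fix $J\ge1$ and put $\kappa=c_1/(2000J)$. Choose sides $\cP_1,\dots,\cP_J$ on which $T/(400J)\le\log p\le T/(100J)$, and a side $\cP_0$ on which $\kappa T/4\le\log p\le\kappa T$.

Fix $y$ with no small aligned form. Let $n$ be uniform in the whole box, and condition on its primes in all the other sides. Then $n=m'r$, where $m'$ is fixed and $r=p_0p_1\cdots p_J\le e^{T/50}$ is random. Call $r$ \emph{low} if $x_{m'r}(y)$ is low. Say that $r\ne r'$ \emph{collide} if both are low and they give the same value of $c_T$. We may assume that some $r$ is low. Then
\begin{equation}\label{e:baselow}
h(x_{m'}(y)a(t))\le T/40\qquad(0\le t\le T).
\end{equation}

\emph{Step 1: collisions come from one field.}
Put $\Lambda=x_{m'}(y)a(T/2)$, and write $x_{m'r}(y)a(T/2)=r^{-1/2}M_r$ with $M_r\subset\Lambda$ of index $r$. If $r$ and $r'$ collide, take $z$ from Lemma~\ref{l:code}(1) and put
\[
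\xi=\sqrt{rr'}\,a(-T/2)za(T/2).
\]
Then $M_r\xi=rM_{r'}$. Since $r\Lambda\subset M_r$, we get $\Lambda\xi\subset\Lambda$. The determinant $\det\xi=rr'$ is not a square, so $\xi$ is not scalar. The diagonal entries of $\xi$ are at most $e^{T/40}$, and the others are at most $e^{-T/2+T/40}$.

The commutator $\xi\xi'-\xi'\xi$ of two such matrices thus has norm $O(e^{-0.45T})$. By \eqref{e:baselow}, a nonzero endomorphism of $\Lambda$ has norm $\gg e^{-T/40}$. So all the $\xi$ commute, and they lie in a single quadratic algebra $E=\Q[\xi]$.

This algebra is a field. Otherwise $\xi-e$ is singular for some integer $e$. The product of its diagonal entries then equals the product of its other two entries, so one of its columns is $O(e^{-T/2+T/40})$. Applying $\xi-e$ to a reduced basis gives a nonzero vector of $\Lambda$ with one coordinate $O(e^{-0.45T})$ and the other $O(e^{0.05T})$. After flowing for time $T/2$ in the appropriate direction, this vector has length $O(e^{-0.2T})$. This contradicts \eqref{e:baselow}.

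\emph{Step 2: visible primes.}
Call a prime \emph{visible} if, whenever $r$ and $r'$ collide, it divides both or neither. Suppose in this step that there is a collision in which $r$ and $r'$ differ only in $p_0$. We bound the probability $\pi_0$ that $r$ has no visible prime factor.

Consider case (i). For that collision, the construction of Step 1 with $m'p_1\cdots p_J$ in place of $m'$ shows that $\xi/(p_1\cdots p_J)$ is an algebraic integer. It generates $E$, and as a matrix it has norm at most $e^{\kappa T+o(T)}$. So $|\operatorname{disc}E|\le e^{3\kappa T}$, and at least a third of the primes in each of $\cP_1,\dots,\cP_J$ are inert in $E$. An inert prime is visible, because $rr'$ is a norm from $E$. Hence $\pi_0\le(2/3)^J$.

Consider case (ii). The polynomials $\det(v,v\xi)$ are rational multiples of one another. Transported back to time $0$, they are rational multiples of a quadratic form $f$ on $y$, irreducible because $E$ is a field. This form is small, since $m'\xi$ preserves $\Lambda_1a(T/2)$ and $T=o(\log N)$.

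Suppose that $r,r'$ collide, $p\mid r$ and $p\nmid mr'$. Then $p$ divides $\det\xi$ exactly once, so $\xi$ is not scalar modulo $p$. Hence $\det(v,v\xi)$ is a $p$-adic unit times $f$. Since $M_r\xi\subset p\Lambda$, the prime $p$ fits $f$. As $f$ is not aligned, $\pi_0\le2e^{-s/10}$.

\emph{Step 3: conclusion.}
Let $|S|=e^{o(T)}$. If there is no collision of the kind assumed in Step 2, then $c_T$ and $p_1,\dots,p_J$ determine $p_0$ for low $r$. If there is one, we use that $c_T$ determines every visible prime factor of a low $r$. Either way, the probability that $r$ is low and $c_T\in S$ is at most
\[
\pi_0+|S|\sum_{i=0}^J|\cP_i|^{-1}\le\pi_0+e^{-\kappa T/5},
\]
where $\pi_0$ is omitted in the first situation. Conditioning on $n\in\cB$ multiplies this bound by at most $|\cX|/|\cB|$. The result is $o(1)$ in case (ii). In case (i) it is $O((2/3)^J)+o(1)$, and $J$ is arbitrary.
\end{proof}

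\subsection{Concluding the proof of Theorem~\ref{t:box}}\label{ss:conclude}
We use a standard consequence of Fano's inequality. For random variables with $e^{O(T)}$ values, changing the joint law by $o(1)$ in total variation changes all entropies by $o(T)$.

We choose the scale by pigeonholing, as in entropy decrement arguments \cite{T2}. Put $e_j=H(\bb_{2^js}(x))/(2^js)$, so that $0\le e_j\ll1$. By \eqref{e:low}, with high probability $\bb_{2T}(x)$ is the product of $\bb_T(x)$ and $\bb_T(xa(T))$. Hence $e_{j+1}\le e_j+\eta$ for $k/3\le j\le2k/3$, where $\eta=o(1)$.

Take integers $M\to\infty$ with $M\eta\to0$ and $M^2\le k/4$. Among $M$ consecutive stretches of $M$ values of $j$, one has $e_j-e_{j+M}\le O(1/M)$. For this $j$ we get $e_{j+i}=e_j+o(1)$ for $0\le i\le M$. So (H3) holds with $T=2^js$.

Fix $j_0$ with $2^{j_0}\ge C_0$, and a side $\cP$ of level $j+j_0$. Partition $\cB$ into classes by prescribing the primes in all the other sides. There are at most $|\cX|/|\cP|=o(|\cB|)$ classes. We may therefore discard the classes with one element, without affecting (H2)--(H4) or the conclusion. Let $n\mapsto n'$ permute each remaining class cyclically. Then $n'$ is also uniform in $\cB$, and $n'/n=p'/p$ for distinct $p,p'\in\cP$.

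The lattice $\Lambda'=n^{-1/2}p\Lambda_{n'}$ has index $d=pp'$ in $x$, and $d^{-1/2}\Lambda'=x_{n'}(y)$. We have $C_0T\le\log d\ll T$, and (H1) holds by Lemma~\ref{l:window}(2). Theorem~\ref{t:crit} gives
\[
\frac1{|\cB|}\sum_{n'\in\cB}\int\bigl|A_T\phi(x_{n'}(y))-m_X(\phi)\bigr|\,d\lambda_W(y)\longrightarrow0.
\]
By Lemma~\ref{l:window}(2) and (3), $\int A_T\phi\circ x_{n'}\,d\lambda_W=\omega^{-1}\lambda_{n'}(\phi)+o(1)$, uniformly in $n'$. Together with Lemma~\ref{l:window}(1), this proves Theorem~\ref{t:box}.\qed

\subsection{From boxes to all integers}
Fix $k$ and let $s$ be large. By Mertens' theorem, the sum $Z_s$ of the reciprocals of the $(k,s)$-ladders satisfies $1\ll_kZ_s\le1$. Let $F_s(n)$ be the number of $(k,s)$-ladders dividing $n$, divided by $Z_s$.

\begin{lemma}\label{l:boxes}
\begin{enumerate}
\item If $\cB_0\subset[1,N]$ and $\sum_{n\in\cB_0}F_s(n)\ge\beta N>0$, then some $(k,s)$-box $\cX\subset[1,2N]$ has $|\cB_0\cap\cX|\ge\frac\beta2|\cX|$.
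\item Fix $J$. Let $s_0\to\infty$ with $s_0=o(\log N)$, and put $s_\nu=2^{(k+1)\nu}s_0$. Then
\[
\frac1N\sum_{n\le N}\Bigl(\frac1J\sum_{\nu<J}F_{s_\nu}(n)-1\Bigr)^2\le O_k(1/J)+o(1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each pair consisting of an integer and a ladder dividing it belongs to exactly one box. The boxes that meet $[1,N]$ lie in $[1,2N]$, so their sizes add up to at most $2NZ_s$. The sizes of their intersections with $\cB_0$ add up to at least $\beta NZ_s$.

(2) This is Tur\'an's variance computation. All the ladders are of size $N^{o(1)}$, and different values of $\nu$ use disjoint sets of primes. So $F_{s_\nu}$, and $F_{s_\nu}F_{s_{\nu'}}$ for $\nu\ne\nu'$, have mean $1+o(1)$. The mean of $F_{s_\nu}^2$ is $O_k(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose the theorem fails. Then there is a sequence of counterexamples in which $\delta\to0$ and $N$ grows as fast as we wish. Put $s_0=\sqrt\delta\log N$, and arrange that $\log\log N=o(s_0)$. Note that $\rho\ge e^{-o(s_0)}$.

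Let $\cB_0$ be the set of $n\le N$ that violate \eqref{e:main}, so that $|\cB_0|>\eps N$. Fix $k$, and apply Lemma~\ref{l:boxes}(2) with $J$ large. Eventually $\sum_{n\in\cB_0}F_s(n)\ge\eps N/2$ for some $s\ge s_0$. So $\cB_0$ has density at least $\eps/4$ in some $(k,s)$-box.

Now let $k\to\infty$ slowly and apply Theorem~\ref{t:box}(i). It yields $n\in\cB_0$ with
\[
\lambda_n(\phi)=\omega(m_X(\phi)+o(1)),\qquad\lambda_n(\psi)=\omega(m_X(\psi)+o(1)),
\]
where $\omega\gg\sqrt\delta\rho$. This $n$ satisfies \eqref{e:main}, a contradiction.
\end{proof}

\section{Applications to continued fractions}\label{s:appl}

Fix $w$ and $\eps$. By Lemma~\ref{l:digits} there are nonnegative $\phi^\pm,\psi^\pm\in C_c(X)$ with
\[
\phi^-\le f_w\le\phi^+,\qquad\psi^-\le f_\varnothing\le\psi^+,\qquad
\Bigl|\frac{m_X(\phi^\pm)}{m_X(\psi^\mp)}-\nug(I_w)\Bigr|\le\frac\eps4.
\]
Apply Theorem~\ref{t:main}, with $\eps/4$, to the two pairs $(\phi^\pm,\psi^\mp)$. Let $\delta_1$ be the smaller of the two resulting constants. Call $n$ \emph{good} for $\lambda$ if \eqref{e:main} holds for both pairs. Below, $\delta$ is a sufficiently small multiple of $\delta_1$.

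\begin{proof}[Proof of Theorem~\ref{t:irr}]
Fix $N$, and suppose the conclusion fails along a sequence $Q\to\infty$. Along a subsequence, the averages of $\delta_{y_\alpha a(t)}$ over $0\le t\le2\log Q$ converge weakly to an invariant measure $\lambda$ of mass at most $1$. By Lemma~\ref{l:digits} its weight is $\rho\gg1/\cL(\alpha)$, so $\rho\ge N^{-\delta_1}$ if $N$ is large. Hence all but $\eps N/2$ of the $n\le N$ are good.

By \eqref{e:branch}, $\lambda_n$ is the corresponding limit for $x_{n\alpha}$. So every limit point of $D_Q(n\alpha,w)$ along the subsequence lies between $\lambda_n(\phi^-)/\lambda_n(\psi^+)$ and $\lambda_n(\phi^+)/\lambda_n(\psi^-)$. For good $n$ it is within $\eps/2$ of $\nug(I_w)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniform}]
For quadratic $\alpha$, apply the previous argument to $\lambda=\lambda^\alpha$. It gives
\begin{equation}\label{e:sandwich}
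\frac{\lambda_n(\phi^-)}{\lambda_n(\psi^+)}\le D(n\alpha,w)\le\frac{\lambda_n(\phi^+)}{\lambda_n(\psi^-)},\qquad
\frac1{2\cL(n\alpha)}\ge\lambda_n(\psi^-).
\end{equation}
Since $\rho\gg1/\cL(\alpha)$, both assertions hold for good $n$.

For rational $\alpha$, use the measure of type (R), whose weight is at least $1/\cL(\alpha)$. Let $n\ge\eps N/2$ be good. By \eqref{e:branch}, $\lambda_n$ is uniform on a segment of the orbit of $x_{n\alpha}$ that begins at time $O_\eps(1)$ and ends after time $2\log q$. By Lemma~\ref{l:digits}, the number of occurrences of $w$ in $n\alpha$ is $|I|\lambda_n(f_w)+O_{w,\eps}(1)$, and the number of digits is $|I|\lambda_n(f_\varnothing)+O_\eps(1)$. Moreover $|I|\lambda_n(f_\varnothing)\gg\delta_1(K+\log N)$. For large $N$ the errors are negligible, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ladder}]
Suppose the statement fails for every $k$. Then there is a sequence of counterexamples with $k\to\infty$ and $k+\log\log N=o(s)$. We have $F_s(n)\ge1$ whenever a $(k,s)$-ladder divides $n$. So Lemma~\ref{l:boxes}(1) gives a box in which the exceptional $n$ have density at least $\frac12e^{-s/k}$. Theorem~\ref{t:box}(ii) and \eqref{e:sandwich} show that $n\alpha$ is $(w,\eps)$-normal for most of these $n$, a contradiction.
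\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quad} and Corollary~\ref{c:shift}]
Take $k$ from Theorem~\ref{t:ladder}. Put $s_\nu=2^{(k+1)\nu}\sqrt{\log N}$, and consider the $\asymp_k\log\log N$ values of $\nu\ge0$ with $s_{\nu+1}\le(\log N)^{3/4}$. By Theorem~\ref{t:ladder}, only $O(N/\log^2N)$ exceptional $n\le N$ are divisible by a ladder at one of these scales.

We use the Kubilius model \cite[Chapter 3]{E}. For $n$ uniform in $[1,N]$, the joint law of the events $p\mid n$ with $\log p\le(\log N)^{3/4}$ is within $O(1/\log N)$, in total variation, of that of independent events of probabilities $1/p$. In the model, the scales produce ladders independently, each with probability $\gg_k1$. So $O(N/(\log N)^c)$ integers $n\le N$ have no such ladder. This proves the estimate in Theorem~\ref{t:quad}.

By the Bombieri--Vinogradov theorem, the computation in Lemma~\ref{l:boxes}(2) remains valid when $n$ runs over the numbers $p+b\le N$. So all but $o(N/\log N)$ of them are divisible by a ladder at one of our scales, and only $o(N/\log N)$ of them are exceptional. A diagonal argument over $w$ and $\eps$ produces the sets of density one.
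\end{proof}

\section{Proof of Theorem~\ref{t:crit}}\label{s:crit}

Let $d=pp'$ with primes $p<p'\le2p$, and let $\cS_d$ be the set of subgroups of index $d$ in $\Z^2$. For large $d$ we have $d\le|\cS_d|\le2d$. The group $\Gamma$ acts transitively on $\cS_d$ from the right, through $\SL_2(\F_p)\times\SL_2(\F_{p'})$. For a function $f$ on $\cS_d$ and a measure $\sigma$ on $\Gamma$, put $f*\sigma(\theta)=\sum_\gamma f(\theta\gamma^{-1})\sigma(\gamma)$. We need two lemmas, which are proved in \S\ref{s:lemmas}.

\begin{lemma}\label{l:expand}
There is an absolute $C_0\ge20$ such that for all $\kappa,\eta>0$ there is $c>0$ with the following property, for large $d$. Let $\sigma$ be a measure of mass at most $1$ on $\{\gamma\in\Gamma:\|\gamma\|\le d^{1/C_0}\}$ that gives mass at most $d^{-\kappa}$ to every coset of every virtually cyclic subgroup. If $f\ge0$ is supported on at most $d^{1-\eta}$ points of $\cS_d$, then $\|f*\sigma\|_2\le d^{-c}\|f\|_2$.
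\end{lemma}

\begin{lemma}\label{l:ld}
For $\phi\in C_c(X)$ and $\eps>0$ there is $c>0$ with the following property, for large $T$. If $d\ge e^{20T}$ and $h(x)\le T$, then at most $e^{-cT}d$ sublattices $\Lambda'\subset x$ of index $d$ satisfy $|A_T\phi(d^{-1/2}\Lambda')-m_X(\phi)|>\eps$.
\end{lemma}

As in \eqref{e:low}, conditions (H1) and (H2) show that the height is $o(T)$ on $[0,RT]$ with high probability. Fix $B=o(T)$, tending to infinity, such that $x$ is low with high probability. Record the sublattice by
\[
\theta_t=\Lambda'a(t)\,g(xa(t))^{-1}\in\cS_d,\qquad\text{so that}\quad\theta_t=\theta_0\,c_t(x).
\]
The variable $\theta_t$ determines $d$ and takes $e^{O(T)}$ values. Write $\bb=\bb_T(x)$. For a discrete random variable $Z$, let $\pr(Z)$ denote the probability of the value that $Z$ takes.

\subsection{The sublattice is nearly independent of the block}
Put $\bb^{(j)}=\bb_T(xa(jT))$. With high probability, $\bb^{(0)},\dots,\bb^{(R-1)}$ determine $\bb_{RT}(x)$, and $\theta_0,\bb^{(0)},\dots,\bb^{(j-1)}$ determine $\theta_{jT}$. The chain rule, Fano's inequality and (H1) give
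\begin{align*}
H(\bb_{RT}(x))&\le H(\theta_0)+\sum_{j<R}H(\bb^{(j)}\mid\theta_{jT})+o(T)\\
&\le O(T)+R\,H(\bb\mid\theta_0)+o(T),
\end{align*}
where the constant in $O(T)$ is independent of $R$. By (H3), the mutual information satisfies $I(\theta_0;\bb)\le O(T/R)+o(T)$. Since $R$ is arbitrary, $I(\theta_0;\bb)=o(T)$.

The pairs $(\theta_0,\bb)$ and $(\theta_T,\bb)$ determine each other unless $\bb$ is the dummy symbol. Also $H(\theta_T)=H(\theta_0)+o(T)$ by (H1). So $I(\theta_T;\bb)=o(T)$ as well.

Mutual information is the mean of $\log\bigl(\pr(\theta,\bb)/(\pr(\theta)\pr(\bb))\bigr)$, and the negative part of this quantity has mean at most $1$. By Markov's inequality, with high probability
\begin{equation}\label{e:indep}
\pr(\theta_0,\bb)\le e^{o(T)}\,\pr(\bb)\min\bigl(\pr(\theta_0),\pr(\theta_T)\bigr).
\end{equation}

\subsection{The sublattice is spread out}
We claim that for every $\eta>0$, with high probability
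\begin{equation}\label{e:spread}
\pr(\theta_0)\le\pr(d)\,d^{-1+\eta}.
\end{equation}

Fix $\kappa>0$. Let $S$ be the set of matrices that are values of $c_T$ at low points and that $\bb$ takes with probability at most $e^{-\kappa T}$. At most $e^{\kappa T}$ values have larger probability. So by (H4), the upper limit of the probability that $\bb\notin S$ tends to $0$ as $\kappa\to0$.

Let $\sigma$ be the law of $\bb$ restricted to $S$. By Lemma~\ref{l:code}(2), it gives mass at most $e^{-\kappa T/2}$ to each coset of a virtually cyclic subgroup. It is supported on matrices of norm at most $e^T\le d^{1/C_0}$. Since $\log d\ll T$, Lemma~\ref{l:expand} applies to $\sigma$.

For each value of $d$ define two functions on $\cS_d$. Let $f'_d$ be the square root of the law of $\theta_T$. Let $f_d$ be the square root of the law of $\theta_0$, restricted to the values that violate \eqref{e:spread}. Both have squared norm at most $\pr(d)$, and $f_d$ is supported on at most $d^{1-\eta}$ points.

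Bound the minimum in \eqref{e:indep} by the geometric mean. The probability that \eqref{e:indep} holds, $\bb\in S$ and \eqref{e:spread} fails is then at most
\[
e^{o(T)}\sum_d\langle f_d*\sigma,f_d'\rangle\le e^{o(T)}\sum_dd^{-c}\,\pr(d)=o(1).
\]
Letting $\kappa\to0$ proves the claim.

\subsection{The neighbour equidistributes}
For each value $\gamma$ of $c_T$ at a low point, fix a low point $x_\gamma$ with $c_T(x_\gamma)=\gamma$. Let $E_{\gamma,d}$ be the set of $\theta\in\cS_d$ such that
\[
|A_T\phi(d^{-1/2}\theta g(x_\gamma))-m_X(\phi)|>\eps.
\]
By Lemma~\ref{l:ld}, $|E_{\gamma,d}|\le e^{-cT}d$. By \eqref{e:indep} and \eqref{e:spread}, the probability that $x$ is low and $\theta_0\in E_{\bb,d}$ is at most $o(1)+e^{o(T)-cT}\max d^\eta$. This is $o(1)$ if $\eta$ is small.

Finally let $x$ be low with $c_T(x)=\gamma$, and put $z=g(x_\gamma)^{-1}g(x)$. Then $\Lambda'=\theta_0g(x_\gamma)z$. By Lemma~\ref{l:code}(1) there is $u=O(B)$ such that
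\[
a(-t-u)za(t)=\pm1+o(1),\qquad\text{uniformly for }3B\le t\le T-3B.
\]
Since $\phi$ is uniformly continuous and $B=o(T)$, the values of $A_T\phi$ at $d^{-1/2}\Lambda'$ and at $d^{-1/2}\theta_0g(x_\gamma)$ differ by $o(1)$. So $|A_T\phi(d^{-1/2}\Lambda')-m_X(\phi)|\le\eps+o(1)$ with high probability. This proves Theorem~\ref{t:crit}.\qed

\section{Proofs of Lemmas~\ref{l:expand} and~\ref{l:ld}}\label{s:lemmas}

\subsection{Expansion}
The proof of Lemma~\ref{l:expand} is the argument of Bourgain and Gamburd \cite{BG}; see \cite{BGS} for squarefree moduli. Recall that an \emph{$M$-approximate subgroup} is a symmetric set $A\ni1$ such that $A^2$ is covered by $M$ translates of $A$. It satisfies $|A^j|\le M^{j-1}|A|$. We use three known facts.
\begin{itemize}
\item[(a)] (Balog--Szemer\'edi--Gowers, \cite[\S1.4]{T1}.) Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2>M^{-1}\|\nu\|_2$, where $M\ge2$. Then there is an $M^{O(1)}$-approximate subgroup $A$ with $|A|\le M^{O(1)}\|\nu\|_2^{-2}$ and $\nu(Ag)\ge M^{-O(1)}$ for some $g$.
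\item[(b)] (Helfgott, \cite[Key Proposition]{H}.) If a symmetric set $A\ni1$ generates $\SL_2(\F_p)$ and $|A|>p^\kappa$, then $A^{O_\kappa(1)}=\SL_2(\F_p)$.
\item[(c)] (Escape from subvarieties, \cite{EMO}.) Let $V$ be a proper subvariety of $\SL_2^4$. There is $j$ such that, for any symmetric set $U\ni1$ generating a Zariski dense subgroup of $\SL_2$, some quadruple of elements of $U^j$ lies outside $V$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{l:expand}]
Choose $\delta$ small in terms of $\kappa$ and $\eta$, and then $c$ much smaller. Suppose that $\|f\|_2=1$ and $\|f*\sigma\|_2>d^{-c}$. Then $\sigma$ has mass at least $d^{-c}$. Normalize it to be a probability measure; the cosets in the statement now have mass at most $d^{c-\kappa}$.

Let $\check\sigma$ be the image of $\sigma$ under inversion, and let $\nu_j$ be the reduction of $(\sigma*\check\sigma)^{*2^j}$ modulo $d$. By Cauchy--Schwarz and transitivity,
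\[
d^{-2^{j+2}c}\le\langle f*\nu_{j+1},f\rangle\le\|\nu_{j+1}\|_\infty\,d^2\,\|f\|_1^2\le\|\nu_j\|_2^2\,d^{3-\eta}.
\]
Since $d^{-3/2}\le\|\nu_j\|_2\le1$, some $j\le2/\delta$ has $\|\nu_{j+1}\|_2>d^{-\delta}\|\nu_j\|_2$. By (a), there is a $d^{O(\delta)}$-approximate subgroup $A$ with
\begin{equation}\label{e:smallA}
|A|\le d^{3-\eta/2}
\end{equation}
and $\nu_j(Ag)\ge d^{-O(\delta)}$.

The first convolution factor of $\nu_j$ is $\sigma$. So there is $S\subset\operatorname{supp}\sigma$ with $\sigma(S)\ge d^{-O(\delta)}$ whose reduction lies in a right translate of $A$. The set $U=SS^{-1}$ reduces into $A^2$, has at least $d^{\kappa/2}$ elements, and lies in no virtually cyclic subgroup. It therefore generates a Zariski dense subgroup.

By Dickson's classification, every proper subgroup of $\SL_2(\F_p)$ satisfies the law
\[
[[g_1^{60},g_2^{60}],[g_3^{60},g_4^{60}]]^2=1.
\]
By (c), this law fails in $\Gamma$ for four elements of $U^{O(1)}$. The left side then has norm $d^{O(1/C_0)}$. So if $C_0$ is large, the law also fails modulo $p$ and modulo $p'$, and $U$ injects into both factors. Thus $U$ generates both factors, and by (b) some $A^j$ with $j=O_\kappa(1)$ projects onto both.

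We claim that $A^{3j}$ contains an element $(1,g')$ with $g'\neq\pm1$. Otherwise $A^j$ would define a surjective homomorphism $\SL_2(\F_p)\to\operatorname{PSL}_2(\F_{p'})$, which is impossible because $p'\nmid p(p^2-1)$.

The whole conjugacy class of $(1,g')$ then lies in $A^{5j}$. It has at least $p'$ elements and generates the second factor. By (b) again, $A^{O_\kappa(1)}$ is the whole group. Hence $|A|\gg d^{3-O_\kappa(\delta)}$, which contradicts \eqref{e:smallA}.
\end{proof}

\subsection{Large deviations}

\begin{proof}[Proof of Lemma~\ref{l:ld}]
We may assume that $|\phi|\le1$. Let $E(T,\eps)=\{x:|A_T\phi(x)-m_X(\phi)|>\eps\}$. We first give a proof of the standard bound
\begin{equation}\label{e:ld}
m_X(E(T,\eps))\ll e^{-c'T},\qquad c'=c'(\phi,\eps)>0.
\end{equation}
Fix a smooth probability density supported in a small neighbourhood of $1\in G$, and let $k_j,k_j'$ be independent samples from it. Let $T_0$ be large. Consider the Markov chain $x_{j+1}=x_jk_ja(T_0)k_j'$, where $x_0$ has law $m_X$. Call step $j$ \emph{bad} if $x_jk_j\in E(T_0,\eps/4)$, and let $\beta$ be the measure of this set.

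Let $M$ be the transition operator on $L^2(X)$, and let $M'$ be the same operator restricted to bad steps. The set $Y$ of points from which the step is bad with probability greater than $\sqrt\beta$ has measure at most $\sqrt\beta$. On $Y$ we use $|M'f|\le M|f|$. Off $Y$, Cauchy--Schwarz gives $|M'f|^2\le\sqrt\beta\,M(|f|^2)$. Hence
\[
\|M'\|\le2\beta^{1/4}+\|M|_{L^2_0}\|,
\]
where $L_0^2$ is the space of functions of mean zero. Both terms tend to $0$ as $T_0\to\infty$, the first by the ergodic theorem and the second by the exponential decay of matrix coefficients of smooth vectors. So for a suitable $T_0$, the probability that at least $\eps R/4$ of the first $R$ steps are bad is at most $2^R\|M'\|^{\eps R/4}\le e^{-R}$.

By the shadowing lemma, the broken orbit $k_0a(T_0)k_0'k_1a(T_0)\cdots$ in $G$ stays close to a true orbit $za(t)$, up to a time change that is small on each step. The element $z$ depends only on the $k_j$ and $k_j'$, so $x_0z$ has law $m_X$. If the neighbourhood was chosen small enough and fewer than $\eps R/4$ steps are bad, then $x_0z\notin E(RT_0,7\eps/8)$. This proves \eqref{e:ld}.

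Now let $O$ be the ball of radius $e^{-2T}$ about $1\in G$. Since $h(x)\le T$, we have $m_X(xO)\gg e^{-6T}$. For large $T$ we also have $E(T,\eps)O\subset E(T,\eps/2)$. Let $\mathcal T_d$ be the Hecke operator that averages over the sublattices of index $d$. Its norm on $L_0^2$ is $O(d^{-1/5})$; see \cite{COU}. The proportion of exceptional sublattices of $x$ is at most the value of $\mathcal T_d1_{E(T,\eps/2)}$ at any point of $xO$. Averaging over $xO$, we find that it is at most
\[
m_X(E(T,\eps/2))+O\bigl(d^{-1/5}e^{3T}\bigr).
\]
By \eqref{e:ld} and the bound $d\ge e^{20T}$, this is exponentially small in $T$.
\end{proof}

\end{document}
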